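\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hbox{}\hfill$\Box$\vspace{.5cm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\GL}{\mathbf{GL}}

\title{Reductions of conformal structures and the Lichnerowicz conjecture for flows on smooth Lorentzian three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed $C^\infty$ Lorentzian three-manifold whose conformal group is essential and not discrete is conformally flat. This settles the Lorentzian Lichnerowicz conjecture for conformal vector fields in dimension three, and removes the hypothesis of real analyticity from a theorem of Frances and Melnick. We also treat discrete groups when the Cotton--York tensor is not nilpotent at some point. The proof uses reductions of the Cartan bundle obtained by normalizing the curvature.

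Keywords: Conformal Lorentzian structures, Cartan connections, Cotton tensor, essential conformal groups.
\end{abstract}

\section{Introduction}

A conformal Lorentzian structure on a three-manifold $M$ is a class $[g]$ of Lorentzian metrics which differ by positive factors. It determines a Cartan connection on a principal bundle $\widehat M\to M$, whose curvature is the Cotton--York endomorphism $C$ (see section \ref{section:Cartan}). The structure is conformally flat exactly when $C=0$. A group of conformal transformations is \emph{essential} if it preserves no metric of $[g]$, and a conformal vector field is essential if its flow is. Throughout the paper $M$ is connected and all data are $C^\infty$.

By the theorem of Ferrand and Obata, the only closed Riemannian manifold with an essential conformal group is the conformal sphere. The Lorentzian Lichnerowicz conjecture, which goes back to \cite{DG}, predicts that a closed Lorentzian manifold of dimension at least three with an essential conformal group is conformally flat. Its version for flows is Conjecture 2 of \cite{DFMPZ}: if such a manifold is not conformally flat, then none of its conformal vector fields is essential. We prove this version in dimension three, in the following stronger form.

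\begin{thm}\label{theorem-intro}
Let $(M,g)$ be a closed Lorentzian three-manifold which is not conformally flat. Suppose that
\begin{enumerate}
\item[(a)] $M$ carries a non-zero conformal vector field, or
\item[(b)] $C$ is not nilpotent at some point.
\end{enumerate}
Then the full conformal group $\Conf(M)$ preserves a smooth metric of $[g]$.
\end{thm}

\begin{cor}\label{corollary-flows}
A closed Lorentzian three-manifold is conformally flat if the identity component of its conformal group is essential. In particular this holds if it carries an essential conformal vector field.
\end{cor}

For real-analytic metrics, Corollary \ref{corollary-flows} is the main theorem of Frances and Melnick \cite{FM}. Their proof uses the extension of local conformal fields along paths, Gromov's stratification, and the fact that flatness on an open set implies flatness everywhere. None of these is available for smooth metrics.

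Our starting point is the method used by Falbel, Mion-Mouton and Veloso for path structures \cite{FMV}. Where the curvature does not vanish they normalize it, which reduces the Cartan bundle canonically, and they read the restrictions on automorphisms from the reduced structure. Here a reduction may degenerate near the zeros of the curvature. We therefore look for reductions given by a metric $\rho^2g$, defined on an open set, with $\rho$ \emph{bounded}. Such a metric has finite volume, so that a non-compact group preserving it is recurrent.

In section \ref{section:Cartan} we recall the Cartan connection and attach two global functions to each conformal vector field. In section \ref{section:reduction} we construct bounded reductions, determine their curvature, and show by an equation along null geodesics that they are defined on all of $M$. When $C$ is nilpotent it has no algebraic invariants. The bound on $\rho$ then comes from Sard's theorem or from an estimate proved in the appendix. Section \ref{section:groups} contains the proof of the theorem and of the following consequence.

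\begin{cor}\label{corollary-groups}
Under the hypotheses of Theorem \ref{theorem-intro}, either $\Conf(M)$ is compact, or the universal cover of $M$ is conformal to $\widetilde{\SL}(2,\R)$ with a left-invariant metric. In both cases, a conformal vector field with a zero has a periodic flow.
\end{cor}

We do not prove the conjecture for all groups. In dimension three one case remains: an infinite discrete conformal group with $C$ nilpotent everywhere.

In arbitrary dimension, Pecastaing treated essential actions of simple Lie groups \cite{P}. For real-analytic metrics, Melnick and Pecastaing treated simply connected manifolds \cite{MP}, and it is proved in \cite{DFMPZ} that conformal vector fields on a closed non-flat manifold are locally inessential. For locally homogeneous structures see \cite{LMZ} and the references in \cite{DFMPZ}. Frances showed that there are many flat essential examples \cite{F1}, and that the conjecture fails in higher signature \cite{F2}. The use of recurrence to produce isotropy (Lemma \ref{lemma:isotropy}) is due to Gromov \cite{Gr}, and we follow the form it takes in \cite{F3,FM}.

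\section{The Cartan connection of a conformal structure}\label{section:Cartan}

Until section \ref{section:groups}, $M$ is closed, oriented and time-oriented, and $G$ is the group of conformal transformations preserving both orientations. For $f\in G$ we write $f^*g=\lambda_f^2g$, with $\lambda_f>0$. Norms $|\cdot|$ refer to a fixed auxiliary Riemannian metric, and $a\lesssim b$ means that $a$ is at most a constant times $b$.

A \emph{null frame} $(Z,E,K)$ satisfies $g(Z,K)=g(E,E)=1$, all other products being zero. The cross product is defined by $g(Y_1\times Y_2,W)=\mathrm{vol}_g(Y_1,Y_2,W)$. In a null frame, $E\times Z=\pm Z$ and $E\times K=\mp K$.

\subsection{The Cotton--York tensor}

Let $P=\mathrm{Ric}-\frac14\mathrm{Scal}\, g$ be the Schouten tensor, which we also view as an endomorphism. In dimension three,
\begin{equation}\label{Riemann}
R(Y_1,Y_2)W=P(Y_2,W)Y_1-P(Y_1,W)Y_2+g(Y_2,W)PY_1-g(Y_1,W)PY_2.
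\end{equation}
The Cotton--York endomorphism is defined by
\begin{equation}\label{Cotton}
C(Y_1\times Y_2)=(\nabla_{Y_1}P)Y_2-(\nabla_{Y_2}P)Y_1.
\end{equation}
It is self-adjoint, trace-free and divergence-free (see \cite{GHHM}). For $\hat g=\rho^2g$ and $\sigma=1/\rho$ one has
\begin{equation}\label{change}
\hat C=\rho^{-3}C,\qquad \hat P\equiv P+\sigma^{-1}\nabla d\sigma \mod g.
\end{equation}
We put
$$
\Omega=\{C\neq 0\},\qquad D_1=g(C\cdot,\cdot),\qquad D_4=g(C\cdot,C\cdot).
$$
By (\ref{change}), $f^*D_p=\lambda_f^{-p}D_p$ for $f\in G$ and $p=1,4$.

At a point of $\Omega$ where $C$ is nilpotent, there is a distinguished null line $\ell$:
\begin{itemize}
\item if $C^2=0$, then $\ell=\mathrm{im}\, C$ and $\ker C=\ell^\perp$;
\item if $C^2\neq0$, then $\ell=\mathrm{im}\, C^2=\ker C$.
\end{itemize}
If $Z$ spans $\ell$, then $D_1$ in the first case, and $D_4$ in the second, is a non-zero multiple of $g(Z,\cdot)^2$.

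\subsection{The connection}\label{section:connection}

The group $G$ preserves the parallelism of $\widehat M$ given by the Cartan connection. Hence it is a Lie group whose orbit maps $G\to\widehat M$ are closed embeddings \cite[Theorem I.3.2]{Ko}. Also, a conformal vector field is determined by its 2-jet at a point. A metric of $[g]$ on an open set defines a natural embedding of its orthonormal frame bundle into $\widehat M$, that is, a reduction of $\widehat M$ to $\SO_0(1,2)$.

We compute in the standard tractor bundle, which is the vector bundle of rank five associated to $\widehat M$ \cite{BEG}. A metric of the conformal class identifies it with $\R\oplus TM\oplus\R$. Its quadratic form is $2sr+g(v,v)$ and its connection is
$$
\nabla_Y(s,v,r)=\big(Ys-g(Y,v),\ \nabla_Yv+sPY+rY,\ Yr-P(Y,v)\big).
$$
The curvature is
\begin{equation}\label{curvature}
\mathcal R(Y_1,Y_2)(s,v,r)=\big(0,\ sW,\ -g(W,v)\big),\qquad W=C(Y_1\times Y_2).
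\end{equation}

\subsection{Invariants of a conformal vector field}

The flow of a conformal field $X$ acts on the tractor bundle, preserving its quadratic form and its connection. Let $\mathcal L_X$ be the corresponding Lie derivative. Then $\K=\nabla_X-\mathcal L_X$ is a smooth field of skew endomorphisms on all of $M$. The relation $[\mathcal L_X,\nabla_Y]=\nabla_{[X,Y]}$ gives the well-known equation (see \cite{Cap})
\begin{equation}\label{transport}
\nabla_Y\K=\mathcal R(Y,X).
\end{equation}
Define two smooth functions on $M$ by
$$
I_1(X)=\tr\K^2,\qquad I_2(X)=\tr \K^4.
$$
They determine the characteristic polynomial of $\K$. They are polynomial in $X$, and
\begin{equation}\label{natural}
I_j(f_*X)\circ f=I_j(X)\qquad (f\in G).
\end{equation}

Near a point where $X\neq0$, a flow box gives a metric of the conformal class for which $X$ is a Killing field. In such a metric $\mathcal L_X(s,v,r)=(Xs,[X,v],Xr)$, so that
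\begin{equation}\label{K}
\K(s,v,r)=\big(-g(X,v),\ \nabla_vX+sPX+rX,\ -P(X,v)\big).
\end{equation}
Let $e_\infty=(0,0,1)$ and $W=C(Y\times X)$. For a skew endomorphism $S$, equation (\ref{curvature}) gives $\tr(S\,\mathcal R(Y,X))=-2\langle (0,W,0),Se_\infty\rangle$. Since $\K e_\infty=(0,X,0)$, we obtain from (\ref{transport})
\begin{equation}\label{dI1}
dI_1(X)(Y)=-4\,g(W,X)=-4\,\mathrm{vol}_g(Y,X,CX).
\end{equation}
If moreover $g(X,X)=1$, then $\nabla_XX=0$. In that case $\K^2e_\infty=(-1,0,-P(X,X))$ and $\K^3e_\infty=(0,-PX-P(X,X)X,0)$. Therefore
\begin{equation}\label{dI2}
dI_2(X)(Y)=8\,g\big(W,\ PX+P(X,X)X\big).
\end{equation}

\begin{prop}\label{prop:tangent}
Suppose that $C$ is nilpotent everywhere. If $I_1(X)$ and $I_2(X)$ are locally constant on $\Omega$, then $X\in\ell$ at each point of $\Omega$.
\end{prop}

\Pf
By (\ref{dI1}), $X$ and $CX$ are linearly dependent on $\Omega$. As $C$ is nilpotent, $CX=0$, and so $X\in\ell^\perp$.

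Suppose that $X\notin\ell$ at a point of $\Omega$. On a small connected neighbourhood $X$ is spacelike, hence $\ker C\neq\ell$ and $C^2=0$. Replace $g$ there by $g/g(X,X)$, for which $X$ is a unit Killing field. Choose a null frame $(Z,X,K)$ with $Z\in\ell$. Then $C=c\,g(Z,\cdot)Z$ with $c\neq 0$. Since $C(K\times X)=\pm cZ$, equation (\ref{dI2}) gives
$$
P(X,Z)=0.
$$
The skew endomorphism $F=\nabla X$ satisfies $FX=0$, so $FZ=\varphi Z$ and $FK=-\varphi K$ for a smooth function $\varphi$. By (\ref{K}), $(0,Z,0)$ is an eigenvector of $\K$ with eigenvalue $\varphi$. The characteristic polynomial of $\K$ is constant, hence $\varphi$ is constant.

A Killing field satisfies $\nabla_YF=R(Y,X)$. Together with (\ref{Riemann}) this gives
\begin{align*}
P(K,K)&=g(R(K,X)X,K)=-g(F^2K,K)=0,\\
-P(X,K)&=g(R(K,X)Z,K)=g\big(\nabla_K(\varphi Z)-F\nabla_KZ,K\big)=d\varphi(K)=0.
\end{align*}
Thus $PX=aX$ for some function $a$. Using $L_XP=0$ for the first line, we get
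\begin{align*}
(\nabla_XP)(K,K)&=-2P(FK,K)=0,\\
(\nabla_KP)(X,K)&=g(\nabla_K(aX),K)-P(FK,K)=0.
\end{align*}
By (\ref{Cotton}), $\pm c=g(C(X\times K),K)=0$, a contradiction.
\EPf

We will also need the following remark.

\begin{lemma}\label{lemma:proportional}
If $X$ and $hX$ are conformal on a connected open set where $X$ has no zero, then the function $h$ is constant.
\end{lemma}

\Pf
The symmetric product of $dh$ and $g(X,\cdot)$ is a multiple of $g$ and has rank at most two. So it vanishes, and $dh=0$.
\EPf

\section{Reductions}\label{section:reduction}

In this section we show that a non-compact group forces a reduction of $\widehat M$ over the whole manifold.

\begin{thm}\label{thm-reduction}
Suppose that $M$ is not conformally flat.
\begin{enumerate}
\item If $C$ is not nilpotent at some point and $G$ is not compact, then $G$ preserves a metric of $[g]$.
\item The same holds if $C$ is nilpotent everywhere and there is a non-zero conformal field $X$ whose centralizer $G_X=\{f\in G: f_*X=X\}$ is not compact.
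\end{enumerate}
\end{thm}

The two parts are proved in Propositions \ref{prop:semisimple} and \ref{prop:null}.

\subsection{Bounded reductions}

Let $H$ be a closed subgroup of $G$.

\begin{dfn}
A bounded reduction for $H$ is a non-empty $H$-invariant open set $V\subset\Omega$, together with a smooth $H$-invariant metric $\hat g=\rho^2g$ on $V$ such that $\rho>0$ is bounded above.
\end{dfn}

We say that a function $c$ on an $H$-invariant set has \emph{weight} $p>0$ if $c\circ f=\lambda_f^{-p}c$ for all $f\in H$. A smooth, bounded, nowhere vanishing function of weight $p$ on $V$ defines the bounded reduction $\hat g=|c|^{2/p}g$.

A non-zero element of $\mathfrak{so}(1,2)$ which is not elliptic is of one of two kinds. It is a \emph{boost}, diagonal in a null frame with distinct eigenvalues, or a \emph{null rotation}, nilpotent with a single Jordan block.

\begin{lemma}\label{lemma:isotropy}
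Suppose that $H$ is not compact and has a bounded reduction $(V,\hat g)$. Let $T$ be a finite family of smooth $H$-invariant tensor fields on $V$. At each $x\in V$, some boost or null rotation of $T_xM$ annihilates $T(x)$.
\end{lemma}

\Pf
The set of points with this property is closed in $V$, because the non-elliptic elements of norm one form a compact set. We show that it has full measure.

For $O\subset V$ open and $Q\subset H$ compact, let $O_Q$ be the set of $x\in O$ such that $f(x)\notin O$ for all $f\in H\setminus Q$. It is closed in $O$. Choose $f_1,f_2,\ldots$ in $H$ with $f_i^{-1}f_j\notin Q$ for $i\neq j$. The sets $f_j(O_Q)$ are disjoint and have the same $\hat g$-volume. As $V$ has finite volume, $O_Q$ is a null set. Let $O$ run through a countable basis and $Q$ through an exhaustion of $H$. We conclude that, for almost every $x$, there is a sequence $f_k\to\infty$ in $H$ with $f_k(x)\to x$.

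Read $L_k=d_xf_k$ as an element of $\SO_0(1,2)$ in a $\hat g$-orthonormal frame near $x$. By section \ref{section:connection}, $L_k\to\infty$. On the other hand $L_k\cdot T(x)=T(f_k(x))\to T(x)$. Orbits of real algebraic actions are locally closed, so each is homeomorphic to the quotient of the group by the stabilizer \cite[Chapters 2 and 3]{Zi}. Hence $L_k=\epsilon_ks_k$, where $\epsilon_k\to1$ and $s_k$ fixes $T(x)$. The stabilizer of $T(x)$ is thus not compact. It has finitely many components, so its Lie algebra contains a non-zero element which is not elliptic.
\EPf

The next lemma will show that our reductions have no boundary. The equation in it is of Ermakov type.

\begin{lemma}\label{lemma:geodesic}
Let $\hat g=\rho^2g$ on an open set $V$, with $\rho$ bounded. Suppose that
$$
\hat P=A\,\hat g+B\,\hat g(\xi,\cdot)^2,
$$
where $B$ is locally constant and $\xi$ is a conformal field on $V$, defined up to sign. Along an affinely parametrized null geodesic $\gamma$ of $g$ in $V$, the number $g(\xi,\gamma')^2$ is constant, and $\sigma=1/\rho\circ\gamma$ satisfies
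\begin{equation}\label{Ermakov}
\sigma''+P(\gamma',\gamma')\,\sigma=B\,g(\xi,\gamma')^2\,\sigma^{-3}.
\end{equation}
Consequently, if $\gamma:[0,t_0]\to M$ is a null geodesic with $\gamma([0,t_0))\subset V$, then $\rho$ is bounded away from zero on $\gamma([0,t_0))$.
\end{lemma}

\Pf
The derivative of $g(\xi,\gamma')$ is $g(\nabla_{\gamma'}\xi,\gamma')$, which vanishes because $\xi$ is conformal and $\gamma'$ is null. Evaluating (\ref{change}) on $(\gamma',\gamma')$ gives (\ref{Ermakov}). Since $\rho$ is bounded, so is the right hand side. Thus $\sigma$ solves a linear equation with bounded coefficients and bounded right hand side on $[0,t_0)$, and it is bounded there.
\EPf

\subsection{Reduction when $C$ is not nilpotent}

\begin{prop}\label{prop:semisimple}
Suppose that $G$ is not compact and that $C$ is not nilpotent at some point. Then
$$
c=(\tr C^2)^6+(\tr C^3)^4
$$
is positive on $M$, and $G$ preserves $\hat g=c^{1/18}g$. The endomorphism $C$ has a simple eigenvalue and a double one. The eigenline of the simple one is spanned locally by a unit spacelike Killing field $\xi$ of $\hat g$.
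\end{prop}

\Pf
The function $c$ is smooth on $M$, has weight $36$, and vanishes exactly where $C$ is nilpotent. So $V=\{c>0\}$ and $\hat g$ form a bounded reduction for $G$. In this paragraph and the next, all tensors refer to $\hat g$.

An endomorphism commuting with a null rotation $N$ is a polynomial in $N$, so it is nilpotent if it is trace-free. By Lemma \ref{lemma:isotropy}, $C$ therefore commutes with a boost at each point of $V$. Being self-adjoint and trace-free, it has the form
$$
C=\kappa\,(3\,\eta\otimes\xi-\Id),\qquad \eta=\hat g(\xi,\cdot),
$$
where $\xi$ is a unit spacelike vector defined up to sign. The normalization of $\hat g$ makes $\kappa$ non-zero and locally constant. Up to scale, the boost fixing $\xi$ is the only element of $\mathfrak{so}(1,2)$ annihilating $C$. By Lemma \ref{lemma:isotropy}, it annihilates every $G$-invariant tensor field. Apply this to $\nabla C$. Since $(\nabla_YC)\xi=3\kappa\nabla_Y\xi$, in a null frame $(Z,\xi,K)$ we have
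$$
\nabla_Z\xi=a_1Z,\qquad \nabla_\xi\xi=0,\qquad\nabla_K\xi=a_2K.
$$
The identity $\operatorname{div}C=0$ gives $a_1+a_2=0$, so $\xi$ is a Killing field. Invariance under the boost also gives $\hat P=A\hat g+B\eta^2$ and $dB\in\R\eta$. As $\xi$ is Killing, $dB(\xi)=0$. Hence $B$ is locally constant.

By Lemma \ref{lemma:geodesic} and the continuity of $c$, a null geodesic starting in $V$ never leaves $V$. Any two points of $M$ are joined by a broken null geodesic. Indeed, null vectors span each tangent space, so the classes of this relation are open by the inverse function theorem. Therefore $V=M$.
\EPf

\subsection{Reduction when $C$ is nilpotent}

For the rest of section \ref{section:reduction} we suppose that $C$ is nilpotent everywhere and that $\Omega\neq\emptyset$. We first describe an arbitrary bounded reduction.

\begin{prop}\label{prop:structure}
Let $(V,\hat g)$ be a bounded reduction for a closed non-compact subgroup $H\subset G$. Then the following hold on $V$.
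\begin{enumerate}
\item $C^2=0$ and $\hat g(\hat C\cdot,\cdot)=\pm\theta^2$, where $\theta=\hat g(Z,\cdot)$ for a unique future-directed null vector field $Z$.
\item Every smooth $H$-invariant function is locally constant.
\item Let $N$ be the cross product with $Z$ for $\hat g$. There are locally constant functions $A,B,m,b$ such that
\begin{equation}\label{structure}
\hat P=A\,\hat g+B\,\theta^2,\qquad \hat\nabla Z=mN+bN^2.
\end{equation}
\end{enumerate}
\end{prop}

\Pf
We omit the hats on $C$, $P$ and $\nabla$. A non-zero nilpotent endomorphism does not commute with a boost. By Lemma \ref{lemma:isotropy}, $C$ commutes with a null rotation. Being self-adjoint and trace-free, it is a multiple of the square of that null rotation. This proves 1.

Up to scale, $N$ is the only element of $\mathfrak{so}(1,2)$ annihilating $C$. By Lemma \ref{lemma:isotropy} again, $N$ annihilates every $H$-invariant tensor field. Thus invariant one-forms are multiples of $\theta$, and invariant endomorphisms are polynomials in $N$. As $P$ is symmetric and $\hat g(\nabla Z,Z)=0$, we obtain (\ref{structure}) with $A,B,m,b$ smooth and $H$-invariant. In particular $dB\in\R\theta$.

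Choose a null frame $(Z,E,K)$ with $NK=E$ and $NE=-Z$. Then $\nabla_EZ=-mZ$ and $\nabla_KZ=mE-bZ$. It follows that $d\theta(K,E)=2m$ and, by (\ref{Cotton}),
$$
\pm1=\hat g(C(E\times K),K)=(\nabla_EP)(K,K)-(\nabla_KP)(E,K)=-2mB-mB.
$$
So $m\neq0$, and $d\theta$ vanishes nowhere.

Let $I$ be a smooth invariant function. Then $dI=h\theta$ with $h$ invariant, hence $dh\wedge\theta=0$. Now $0=ddI=h\,d\theta$ gives $h=0$. This proves 2, which in turn completes the proof of 3.
\EPf

\subsubsection{Reductions defined by invariant functions}

The next statement does not assume that a bounded reduction exists.

\begin{prop}\label{prop:functions}
Let $H\subset G$ be closed and not compact. Every $H$-invariant function $I\in C^\infty(M)$ is locally constant on $\Omega$.
\end{prop}

\Pf
Suppose that $O=\Omega\cap\{dI\neq0\}$ is not empty. If $C^2$ vanishes identically on $O$, put $p=1$. Otherwise put $p=4$ and replace $O$ by $O\cap\{C^2\neq0\}$. In both cases $O$ is open and $H$-invariant, and $D_p$ has rank one and kernel $\ell^\perp$ on $O$. We construct a bounded reduction with $V\subset O$, which contradicts part 2 of Proposition \ref{prop:structure}.

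The functions $g(\nabla I,\nabla I)$ and $D_p(\nabla I,\nabla I)$ are smooth on $M$, hence bounded. They have weights $2$ and $p+4$. If one of them is not identically zero on $O$, it defines the required reduction.

Otherwise $\nabla I$ is null and orthogonal to $\ell$, so it spans $\ell$. Then $D_p=c\,dI^2$ on $O$, where $c$ is smooth, nowhere zero and of weight $p$. By Sard's theorem, the critical values of $I$ on the closed manifold $M$ form a compact null set. The open set $I(O)$ therefore contains an interval $[u_1,u_2]$, with $u_1<u_2$, made of regular values. On the compact set $I^{-1}([u_1,u_2])$ the norm $|dI|$ has a positive lower bound. Hence $c$ is bounded on the invariant open set $V=O\cap I^{-1}((u_1,u_2))$, and it defines the required reduction.
\EPf

\subsubsection{The reduction defined by a conformal vector field}

\begin{prop}\label{prop:null}
Let $X$ be a non-zero conformal field such that $G_X$ is not compact. Then $X$ is null and nowhere zero, and $D_1=c\,g(X,\cdot)^2$ for a nowhere vanishing function $c$ on $M$. The metric $|c|^{2/5}g$ is $G$-invariant.
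\end{prop}

\Pf
By (\ref{natural}), the functions $I_j(X)$ are $G_X$-invariant. Propositions \ref{prop:functions} and \ref{prop:tangent} show that $X\in\ell$ on $\Omega$. Put $V=\Omega\cap\{X\neq0\}$. This set is not empty, because $X$ does not vanish identically on any open set.

On $V\cap\{C^2\neq0\}$ we have $D_4=c_4\,g(X,\cdot)^2$. The function $c_4$ has weight $8$ for $G_X$, and it is bounded by Lemma \ref{lemma:bound} of the appendix. If this set were not empty, we would get a bounded reduction contradicting part 1 of Proposition \ref{prop:structure}. So $C^2=0$ on $V$, and
\begin{equation}\label{D1}
D_1=c\,g(X,\cdot)^2\qquad\mbox{on } V.
\end{equation}
Here $c$ has weight $5$ and is bounded, by the same lemma. With $\rho=|c|^{1/5}$ we obtain a bounded reduction $(V,\hat g)$ for $G_X$. By (\ref{change}), $\hat g(\hat C\cdot,\cdot)=\pm\hat g(X,\cdot)^2$. On a connected component $V_0$ of $V$, equations (\ref{structure}) therefore hold with $Z=\pm X$ and with constant coefficients. We show that $V_0=M$.

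First, a null geodesic $\gamma$ which starts in $V_0$ in a direction different from $\ell$ never leaves $V_0$. Indeed, $g(X,\gamma')$ is a non-zero constant, so $X\neq0$ at a first exit point. By Lemma \ref{lemma:geodesic} and (\ref{D1}), also $D_1\neq0$ there. That point would then belong to $V$, and so to $V_0$.

Choose $\epsilon>0$ such that all geodesics of $g$ with $|\gamma'(0)|=1$ are defined on $[-\epsilon,\epsilon]$ and satisfy $|\gamma'|\leq2$ there. Consider such a geodesic which is null, starts in $V_0$, and is not tangent to $\ell$. Since $\sigma^{-3}=\rho^4\sigma$, equation (\ref{Ermakov}) gives $|\sigma''|\leq k^2\sigma$, with $k>0$ independent of $\gamma$. The function $u=\sigma'/\sigma$ satisfies $u'\leq k^2-u^2$ and is finite on $[-\epsilon,\epsilon]$. By comparison, $|u(0)|\leq k\coth(k\epsilon)$. The directions we used are dense in the null cone, so
\begin{equation}\label{Harnack}
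|d\log\rho|\lesssim1\qquad\mbox{on }V_0.
\end{equation}

Next, $N=\pm\rho\,X\times\cdot$ in terms of the cross product of $g$. As $\rho$ and $X$ are bounded, (\ref{structure}) gives $|\hat\nabla X|\lesssim|X|$. The tensor $\hat\nabla-\nabla$ is bounded by (\ref{Harnack}). Therefore
\begin{equation}\label{Gronwall}
|\nabla X|\lesssim|X|\qquad\mbox{on }V_0.
\end{equation}
If $V_0\neq M$, there is a curve of finite length in $V_0$ which tends to a point of $\partial V_0$. By (\ref{Harnack}) and (\ref{Gronwall}), both $\rho$ and $|X|$ stay bounded away from zero along it. By (\ref{D1}) the limit point lies in $V$, which is impossible. Hence $V_0=M$.

Finally let $f\in G$. The centralizer of $f_*X$ is conjugate to $G_X$, so it is not compact, and $f_*X$ is also tangent to $\ell$. By Lemma \ref{lemma:proportional}, $f_*X$ is a constant multiple of $X$. Multiplying $X$ by a constant multiplies $\hat g$ by a constant. So $f$ is a homothety of $\hat g$, and it is an isometry because $M$ has finite volume.
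\EPf

\section{Conformal groups of non-flat structures}\label{section:groups}

\subsection{Centralizers}

It remains to find a vector field to which Proposition \ref{prop:null} applies. We keep the conventions of section \ref{section:Cartan} for one more statement.

\begin{prop}\label{prop:centralizer}
Suppose that $M$ is not conformally flat, that $C$ is nilpotent everywhere, and that $G$ is neither discrete nor compact. Then $G_X$ is not compact for some conformal field $X\neq0$.
\end{prop}

\Pf
If the identity component $G^0$ is not compact, it contains a closed subgroup isomorphic to $\R$, and we take its generator.

Suppose that $G^0$ is compact, and let $\mathfrak z$ be the center of its Lie algebra. It is the Lie algebra of a torus, so the action of $G$ on $\mathfrak z$ preserves a lattice. Assume first that this action has finite image. A semisimple Lie algebra has a finite outer automorphism group, so $\Ad(G^0)$ has finite index in $\Ad(G)$. Then $G^0\cdot\ker\Ad$ has finite index in $G$. Hence $\ker\Ad$ is not compact, and any $X\neq0$ will do.

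We now exclude an infinite image. It requires $\dim\mathfrak z\geq2$. A torus acting effectively on a connected manifold acts freely on a dense open set, so $\dim\mathfrak z\leq3$. In case of equality the torus acts simply transitively and preserves a metric of $[g]$, which is then flat. Thus $\dim\mathfrak z=2$.

An infinite subgroup of $\GL(2,\Z)$ contains an element of infinite order, and such an element has real eigenvalues. Taking its square, we find $f\in G$ whose action $L$ on $\mathfrak z$ has infinite order and positive eigenvalues. The closure $H$ of the group generated by $f$ is not compact.

Fix $j\in\{1,2\}$. For $x\in M$, let $q_x$ be the polynomial $X\mapsto I_j(X)(x)$ on $\mathfrak z$. By (\ref{natural}), $q_{f^k(x)}=q_x\circ L^{-k}$ for all $k\in\Z$, and this sequence is bounded because $M$ is compact. The action of $L$ on polynomials has positive eigenvalues, so a vector with bounded two-sided orbit is fixed. Hence $q_{f(x)}=q_x$.

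It follows that $I_j(X)$ is $H$-invariant for every $X\in\mathfrak z$. By Propositions \ref{prop:functions} and \ref{prop:tangent}, all the fields of $\mathfrak z$ are tangent to the line $\ell$ on $\Omega$. This contradicts the density of the two-dimensional orbits.
\EPf

\subsection{Proof of Theorem \ref{theorem-intro}}

Let $M'$ be the smallest connected cover of $M$ which is orientable and time-orientable. It is a finite normal cover, and conformal transformations and vector fields lift to it. Let $G\subset\Conf(M')$ be the subgroup preserving both orientations.

If $G$ is compact, it preserves a metric of the conformal class, by averaging. If it is not, the same conclusion follows from Theorem \ref{thm-reduction} and Proposition \ref{prop:centralizer}. Since $G$ has finite index, this metric has finitely many images under $\Conf(M')$. The geometric mean of their conformal factors defines a $\Conf(M')$-invariant metric. It descends to a $\Conf(M)$-invariant metric on $M$.
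\EPf

Corollary \ref{corollary-flows} follows, since an essential connected group is non-trivial and so (a) holds.

\subsection{Homogeneous structures}

For Corollary \ref{corollary-groups} only, we use the classification of Frances \cite{F3}, which extends Zeghib's result for flows \cite{Ze}. If a smooth closed Lorentzian three-manifold has a non-compact isometry group, then its universal cover is isometric either to $\widetilde{\SL}(2,\R)$ with a left-invariant metric, or to $\R^3$ with a metric of one of the forms
$$
dt^2+2a(t)\,du\,dv,\qquad a(v)(dt^2+2\,du\,dv).
$$

{\em Proof of Corollary \ref{corollary-groups}}.
The two displayed metrics are conformally flat. The first assertion thus follows from Theorem \ref{theorem-intro}.

For the second we may work on $M'$. Let $X\neq0$ be a conformal field and let $H$ be the closure of its flow. Suppose that $H$ is not compact. If $C$ is nilpotent everywhere, then $X$ has no zero by Proposition \ref{prop:null}. Otherwise Proposition \ref{prop:semisimple} applies, and Lemma \ref{lemma:isotropy} for $H$ and the pair $(\hat C,X)$ gives $X\in\R\xi$ at each point. By Lemma \ref{lemma:proportional}, $X$ again has no zero.

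So if $X$ has a zero $x$, then $H$ is a compact torus fixing $x$. It acts faithfully and conformally on $T_xM'$, hence it is a circle.
\EPf

\section{Appendix: division by a null conformal field}

We prove here the bound used in Proposition \ref{prop:null}. It is in the spirit of Glaeser's inequality for non-negative functions \cite{Gl}. Where a null conformal field is small, its direction turns quickly. A smooth quadratic form can follow that direction only if it is small as well.

\begin{lemma}\label{lemma:bound}
Let $X$ be a non-zero conformal field on a closed Lorentzian three-manifold $M$, and let $D$ be a smooth field of quadratic forms on $M$. Let $O$ be an open set on which $X$ is null and nowhere zero, and on which $D=c\,g(X,\cdot)^2$. Then $c$ is bounded on $O$.
\end{lemma}

\Pf
Fix $x\in O$, and put $z=|X_x|$, $Z=X_x/z$ and $a=|(\nabla X)_x|/z$. Complete $Z$ to a null frame $(Z,E,K)$ of uniformly bounded norm. The constants below do not depend on $x$, because the null vectors of norm one form a compact subset of $TM$. We prove that
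\begin{equation}\label{two}
1\lesssim z(1+a^2),\qquad\quad |c(x)|\,z^2(1+a^4)\lesssim1.
\end{equation}
Together these inequalities give $|c(x)|\lesssim1$.

{\em First inequality}. Write $L_Xg=2\psi g$. A conformal field satisfies
\begin{equation}\label{second}
\nabla^2_{Y,Y}X=R(Y,X)Y+2\,d\psi(Y)\,Y-g(Y,Y)\nabla\psi.
\end{equation}
Differentiating $g(X,X)=0$ twice on $O$ gives $g(\nabla^2_{Y,Y}X,X)=-g(\nabla_YX,\nabla_YX)$. Substitute (\ref{second}) and divide by $z$. For $|Y|=1$ we obtain, at $x$,
$$
\big|\,2\,d\psi(Y)\,g(Z,Y)-d\psi(Z)\,g(Y,Y)\,\big|\lesssim z(1+a^2).
$$
The linear map sending a covector $\chi$ to the quadratic form $2\chi\, g(Z,\cdot)-\chi(Z)g$ is injective, since the first term has rank at most two. Hence $|d\psi|\lesssim z(1+a^2)$ at $x$. By (\ref{second}), the whole 2-jet of $X$ at $x$ has norm $\lesssim z(1+a^2)$. This 2-jet vanishes nowhere on the compact manifold $M$, so its norm has a positive lower bound. The first inequality follows.

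{\em Second inequality}. The endomorphism $(\nabla X)_x$ belongs to $\R\Id\oplus\mathfrak{so}(T_xM)$ and takes values in $Z^\perp$. An element of $\R\Id\oplus\mathfrak{so}(T_xM)$ with values in $\R Z$ is zero: its symmetric part has rank at most two and so vanishes, and a skew endomorphism has even rank. Consequently there is $Y\in T_xM$, with $|Y|=1$, such that
$$
\tau=g(\nabla_YX,E)/z\qquad\mbox{satisfies}\qquad a\lesssim|\tau|.
$$
Extend the frame $(Z,E,K)$ by parallel transport along the geodesic $\gamma$ with $\gamma'(0)=Y$, and write $X=x_1Z+x_2E+x_3K$ along $\gamma$. Then $x_1(0)=z$, $x_2(0)=0$ and $x_2'(0)=z\tau$. Near $t=0$ the field $X$ is null, so
$$
g(X,Z)=x_3=-\frac{x_2^2}{2x_1}=-\frac12\, z\tau^2t^2+O(t^3).
$$
It follows that
$$
D(Z,Z)=\frac14\,c(x)\,z^2\tau^4t^4+O(t^5).
$$
The fourth derivative of the left hand side at $t=0$ is $(\nabla^4_{Y,Y,Y,Y}D)(Z,Z)$, which is uniformly bounded because $D$ is smooth on $M$. Thus $|c(x)|z^2a^4\lesssim1$. Moreover $|c(x)|z^2=|D(K,K)|\lesssim1$ at $x$. This proves the second inequality in (\ref{two}).
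\EPf

\end{document}
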